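\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,lmodern,enumitem}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,inner=3.2cm,outer=3.2cm]{geometry}
\setlist[enumerate]{label={\upshape(\roman*)}}
\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Lemma,numberlike=thm]{lem}
\declaretheorem[name=Corollary,numberlike=thm]{cor}
\declaretheorem[name=Proposition,numberlike=thm]{prop}
\declaretheorem[name=Question,numberlike=thm]{question}
\declaretheorem[name=Definition,numberlike=thm,style=definition,qed=\(\blacklozenge\)]{defn}
\crefname{thm}{Theorem}{Theorems}
\crefname{lem}{Lemma}{Lemmas}
\crefname{prop}{Proposition}{Propositions}
\crefname{cor}{Corollary}{Corollaries}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
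\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Cu}{\mathrm C^*_u}
\newcommand{\KO}{\mathrm{KO}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title{A uniformly contractible manifold\\ without zero in the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all large $n$ we construct a complete, uniformly contractible Riemannian metric on $\R^n$ whose Hodge Laplacian is invertible in every degree. This disproves Gromov's zero-in-the-spectrum conjecture for uniformly contractible manifolds. The metric does not have bounded geometry. Among simplicial complexes we give a counterexample which has bounded geometry and is even Gromov hyperbolic.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

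\section{Introduction}

A metric space is \emph{uniformly contractible} if for every $r$ there is an $R$ such that each ball of radius $r$ can be contracted inside the concentric ball of radius $R$. Gromov \cite{Gro86} conjectured that this purely topological kind of largeness has two analytic consequences for a complete Riemannian manifold. The scalar curvature should not be uniformly positive, and zero should lie in the spectrum of the Laplacian on $L^2$-forms of some degree. The second statement is the \emph{zero-in-the-spectrum conjecture}; see \cite{Gro93,Lott,Yu97}.

Coarse index theory treats both statements at once, by showing that the spin Dirac operator and the signature operator are not invertible \cite{Roe93}. This succeeds for manifolds of finite asymptotic dimension \cite{Yu98}, and for manifolds of bounded geometry which coarsely embed into Hilbert space \cite{Yu00}. Engel and Wulff \cite{EW} recently gave the argument a general form. In their work a submanifold of non-zero index obstructs invertibility as soon as its Thom class lifts through a relative version of the co-assembly map of \cite{EM}, and they ask when such a lift exists \cite[Question 1.7]{EW}. Gromov's conjectures belong to the most basic case, a point in a uniformly contractible manifold.

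The situation changed in 2026. The coarse Novikov conjecture, on which the index theoretic approach rests, was disproved for a disjoint union of finite graphs \cite{OAI1}. The scalar curvature conjecture turned out to be true nevertheless, by arguments which deform the metric and use the curvature bound itself \cite{OAI2,OAI3,MWXYZ}. These developments do not decide the spectral conjecture. The manifolds without zero in the spectrum found by Farber and Weinberger \cite{FW} and by Higson, Roe and Schick \cite{HRS} are universal covers that are not contractible, and the groups without $\ell^2$-homology found by Sauer and Thumann \cite{ST} are infinite dimensional.

Our main result is that the spectral conjecture is false.

\begin{thm}[\Cref{thm:main}]\label{intro:main}
There is an $n_0$ such that for every $n\ge n_0$ the manifold $\R^n$ carries a complete, uniformly contractible Riemannian metric whose Hodge Laplacian satisfies $\Delta\ge1$ on $L^2$-forms of all degrees.
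\end{thm}

The conjecture is often stated with the additional hypothesis of bounded geometry, or only for universal covers of closed aspherical manifolds. Our metric does not have bounded geometry, and we do not settle these special cases for manifolds. For complexes, where the same question makes sense for the combinatorial Laplacians, bounded geometry does not help.

\begin{thm}[\Cref{thm:complex}]\label{intro:complex}
There is a uniformly contractible, Gromov hyperbolic simplicial complex of dimension three and of bounded degree whose combinatorial Laplacians on $\ell^2$-chains are all invertible.
\end{thm}

By Yu's theorem \cite{Yu98}, a complex as in \Cref{intro:complex} cannot be a manifold. It is a mapping telescope of complexes modelled on Pontryagin's surfaces \cite{Pon}. These have no rational homology, but they allow every real chain to be spread over many sheets, which decreases its $\ell^2$-norm.

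To prove \Cref{intro:main} it is not enough to make an index vanish. A spectral gap for $\Delta$ is a cohomological property. It is insensitive to bi-Lipschitz changes of the metric, and the surgeries by which one would produce it destroy contractibility. We therefore proceed in three steps.

First, in \Cref{sec:coarse}, we put a uniformly contractible metric $\varrho$ on $\R^3$ by declaring the edges of a large graph of expanders to be short. Kazhdan projections let this graph play the role of a horoball bounded by $\R^3$, although its high levels contain no short cycles. The use of such projections goes back to \cite{HLS}, and the discovery that the index of a coarsely essential class can vanish is due to \cite{OAI1}. We use no results from these two papers.

Second, in \Cref{sec:three}, we turn the vanishing of the index into an actual spectral gap by Dehn surgery. This step is in the spirit of \cite{FW,HRS}, but takes place in the middle dimension.

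\begin{thm}[cf.\ \Cref{thm:three}]
There is a complete three-manifold $F$ of bounded geometry with invertible Hodge Laplacian from which $\R^3$ is obtained by surgery on a locally finite link whose components are uniformly bounded with respect to $\varrho$.
\end{thm}

Third, in \Cref{sec:final}, we undo the surgeries without losing the gap. This becomes possible after multiplying with a hyperbolic space $\Hy^k$. \Cref{intro:complex} provides a warped product $\Hy^k\times S^1$ with short circles and without zero in the spectrum. We use these circles as the meridians of the link, and then the Dehn fillings are invisible to $L^2$-cohomology.

In particular, uniform contractibility is not an answer to the question of Engel and Wulff.

\begin{cor}[\Cref{cor:thom}]
For the metrics of \Cref{intro:main} with $n$ even, the Thom class of a point does not lie in the image of the coarse co-assembly map.
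\end{cor}

The following problem remains.

\begin{question}
Is there a uniformly contractible manifold of bounded geometry, or even a universal cover of a closed aspherical manifold, without zero in the spectrum?
\end{question}

\section{Recapitulation of \texorpdfstring{$L^2$}{L2}-cohomology and index theory}

Forms, chains and $\mathrm C^*$-algebras are real, except in \Cref{cor:thom}. The letter $C$ denotes constants which may change from line to line.

\subsection{Acyclic manifolds and complexes}

Let $N$ be a Riemannian manifold, not necessarily complete, and $w$ a positive smooth function on it. We write $\Omega(N;w)$ for the complex of all forms $\omega$ such that $\omega$ and the distribution $d\omega$ are square integrable with respect to $w\,d\mathrm{vol}$.

\begin{defn}
We call $\Omega(N;w)$ \emph{acyclic} if each of its closed forms has a primitive in $\Omega(N;w)$. We call $N$ acyclic if $\Omega(N;1)$ is acyclic. A cell complex of bounded geometry is acyclic if its complex of $\ell^2$-chains is exact.
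\end{defn}

Here a cell complex has bounded geometry if it has finitely many types of closed cells and every vertex lies in a bounded number of cells. It is acyclic if and only if all its combinatorial Laplacians are invertible. Acyclicity of a manifold depends only on the bi-Lipschitz class of the metric.

\begin{lem}[cf.\ \cite{BL}]\label{lem:basic}
Let $N$ be complete and oriented.
\begin{enumerate}
\item $N$ is acyclic if and only if zero is not in the spectrum of its Hodge Laplacian. If $\dim N=3$, exactness in degrees $2$ and $3$ suffices.
\item $\Omega(N;w)$ is acyclic if and only if $\Omega(N;w^{-1})$ is.
\item If $\Omega(N;w)$ is acyclic, then so is $\Omega(Q\times N;w)$ for every Riemannian manifold $Q$. Primitives can be chosen with a norm bound independent of $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim follows from the Hodge decomposition and the Hodge star. For the second, the unitary $\omega\mapsto w*\omega$ identifies the adjoint of one complex with the other, by completeness. For the third, let the bounded contraction $d^*\Delta^{-1}$ of $\Omega(N;w)$ act in the second variable.
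\end{proof}

We also use the $L^2$-de Rham theorem \cite{Dod,GKS}. If $N$ has bounded geometry and is triangulated with bounded geometry, then $\Omega(N;1)$ is homotopy equivalent to the complex of $\ell^2$-cochains through bounded operators of bounded propagation. The same operators give such an equivalence for every weight whose logarithm has bounded oscillation on unit balls.

\subsection{The uniform index of a three-manifold}

Let $Y$ be a connected graph of bounded degree. Its uniform Roe algebra $\cA=\Cu(Y)$ is the norm closure of the operators of finite propagation on $\ell^2(Y)$, the $\ell^2$-space of the vertex set. A \emph{three-manifold over $Y$} is a complete oriented three-manifold $N$ of bounded geometry with a map $q$ to the vertices of $Y$ such that unit balls have uniformly bounded images and each fibre is covered by a bounded number of unit balls. Its odd signature operator
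\[
D=\begin{pmatrix}0&d^*\\ d&*d\end{pmatrix}\quad\text{on }L^2(N;\Lambda^0\oplus\Lambda^1)
\]
is self-adjoint and satisfies $D^2=\Delta$.

Consider the operators $\xi\colon\ell^2(Y)\to L^2(N;\Lambda^0\oplus\Lambda^1)$ for which the sections $\xi\delta_y$ are uniformly bounded with all derivatives and supported in $q^{-1}(B(y,R))$ for some fixed $R$. Their closure $\cE(N)$ is a countably generated Hilbert $\cA$-module. By finite propagation speed and elliptic regularity, $f(D)$ is a compact operator on this module for every $f\in\mathrm C_0(\R)$. If $T=\chi(D)$ for a normalizing function $\chi$, then $T^2-1$ is compact, and so is the commutator of $T$ with a function all of whose derivatives are bounded; cf.\ \cite{Roe88,Spa}. Hence $(\cE(N),T)$ is an odd Kasparov cycle. Its class is the \emph{uniform index}
\[
\ind(N)\in\KO_{-1}(\Cu(Y)).
\]
It is additive under disjoint unions and natural under inclusions of graphs. A cycle represents zero if its operator has an invertible compact perturbation. We need the following form of the converse.

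\begin{lem}\label{lem:border}
If $\ind(N)=0$, then there are $m$, an adjointable $K\colon\cA^m\to\cE(N)$ and a self-adjoint $A\in M_m(\cA)$ such that $\left(\begin{smallmatrix}D&K\\K^*&A\end{smallmatrix}\right)$ is invertible.
\end{lem}

\begin{proof}
Take $T=D(1+D^2)^{-1/2}$. Since homotopy and stable operator homotopy of cycles agree \cite{Kas}, the sum of our cycle with some degenerate cycle is a compact perturbation of a self-adjoint involution. By the stabilization theorem we can take the degenerate cycle to be $\cA^\infty$ with a diagonal matrix of signs. Truncating, we find a finite diagonal matrix $e$ of signs and a compact self-adjoint $k$ on $\cE(N)\oplus\cA^l$ such that $(T\oplus e)+k$ is invertible.

We may assume that $k$ is unchanged under multiplication by $\phi(D)\oplus1$ for some compactly supported $\phi$. Multiplication by $(1+D^2)^{1/4}\oplus1$ on both sides then gives an invertible operator $(D\oplus e)+V$ with $V$ compact and self-adjoint. After a small perturbation, the upper left corner of $V$ is $K_+K_+^*-K_-K_-^*$ with $K_\pm\colon\cA^{l'}\to\cE(N)$. Now $(D\oplus e)+V$ is a Schur complement in
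\[
\begin{pmatrix}D&V_{12}&K_+&K_-\\V_{21}&e+V_{22}&0&0\\K_+^*&0&-1&0\\K_-^*&0&0&1\end{pmatrix},
\]
so this matrix is invertible as well.
\end{proof}

\section{Acyclic telescopes}

\subsection{Spreading out the chains of a two-complex}

Simplices are regular with edges of length one. For a simplicial complex $K$ of dimension at most two, let $\bar K$ be obtained by dividing each edge into $40$ equal parts and each triangle into $1600$ equilateral triangles. Fix a simplicial approximation $s\colon\bar K\to K$ of the identity. A simplicial map into $\bar K$ is $\frac1{20}$-Lipschitz when viewed as a map into $K$.

\begin{lem}\label{lem:spread}
For every $d_0$ there is a constant $C$ with the following property. If $K$ has dimension at most two and degree at most $d_0$, then there are a complex $K'$ of dimension at most two and degree at most $25$ and a simplicial map $\pi'\colon K'\to\bar K$ such that, with $\pi=s\circ\pi'$:
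\begin{enumerate}
\item $\pi'$ is onto, and the preimage of a simplex contains at most $C$ simplices;
\item there is a chain map $P$ from the $\ell^2$-chains of $K$ to those of $K'$ with $\|P\|\le\frac12$ and $\pi P=1$;
\item $P\pi$ is homotopic to the identity through a chain homotopy of norm at most $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Replace each vertex $v$ of $\bar K$ by a path $G_v$, attach the edges at $v$ to different vertices of this path, and subdivide each edge $e$ into a path $G_e$. This gives a graph $G$ of degree at most three with a simplicial collapse onto the one-skeleton of $\bar K$. Each triangle $f$ of $\bar K$ determines an embedded cycle $\gamma_f$ in $G$. We subdivide so often that we can pick pairwise different vertices $v_f\in\gamma_f$. Colour the triangles by $1,\dots,c$ so that intersecting triangles have different colours. The number $c$ and the lengths of all these paths are bounded in terms of $d_0$.

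Let $\Theta$ be a binary tree with $\nu$ leaves, with a path $\ell=\ell_0,\ell_1,\dots,\ell_c$ attached to each leaf $\ell$. For a triangle $f$ of colour $i$ we define a loop in $G\times\Theta$. It walks around the tree $\{v_f\}\times\Theta$, passing each edge twice, and at its first visit to each point $(v_f,\ell_i)$ it runs once through $\gamma_f\times\{\ell_i\}$. All these loops together visit any given vertex at most five times.

Let $K'$ be $G\times\Theta$, triangulated by diagonals, with a disc $B_f$ attached along each of these loops. We triangulate $B_f$ by a collar with one new vertex for each boundary edge and a zigzag inside. Then $K'$ has degree at most $15+2\cdot5=25$, and $B_f$ has at most $C(d_0)\nu$ triangles. Define $\pi'$ on $G\times\Theta$ by projecting to $G$ and collapsing, and send the inner vertices of $B_f$ to a vertex of $f$.

Choose vertices $\bar v\in G_v$. For an edge $e$ from $v$ to $v'$ let $\bar e$ be the path from $\bar v$ to $\bar v'$ in $G_v\cup G_e\cup G_{v'}$. Put
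\[
\bar Pv=\frac1\nu\sum_\ell\bar v\times\ell,\qquad
\bar Pe=\frac1\nu\sum_\ell\bar e\times\ell,\qquad
\bar Pf=\frac1\nu\Big(B_f\pm\sum_\ell\gamma_f\times[\ell_0,\ell_i]\Big).
\]
Since $\partial B_f=\sum_\ell\gamma_f\times\ell_i$, one choice of the sign makes $\bar P$ a chain map, and then $\pi'\bar P=1$. Each of these chains has coefficients $\pm1/\nu$ on at most $C(d_0)\nu$ simplices, and each simplex occurs in at most $C(d_0)$ of them. Hence $\|\bar P\|\le C(d_0)\nu^{-1/2}$. For large $\nu$, the composition $P$ of $\bar P$ with the subdivision operator satisfies (ii).

For a simplex $\sigma$ of $K$, let $K'_\sigma$ be the part of $K'$ constructed from $\bar\sigma$. Up to homotopy it is the one-skeleton of $\bar\sigma$ with a disc attached along the $\nu$-th power of the boundary of each triangle. It therefore has the real homology of a point. Both $P\pi$ and the identity preserve the subcomplexes $K'_\sigma$, of which there are finitely many types. The acyclic carrier lemma gives (iii).
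\end{proof}

\begin{prop}\label{prop:telescope}
Let $K_0,K_1,\dots$ be complexes of dimension at most two and uniformly bounded degree such that $K_{k+1}$ contains $K_k'$. Then the union of the $K_k$ and of the mapping cylinders of $\pi\colon K_k'\to K_k$ is an acyclic cell complex of bounded geometry.
\end{prop}

\begin{proof}
Its complex of $\ell^2$-chains is the mapping cone of
\[
\iota-\pi\colon\bigoplus_kC_*(K_k')\to\bigoplus_kC_*(K_k),
\]
where $\iota$ is the inclusion into the next level. The chain map $(\iota-\pi)P=\iota P-1$ is invertible because $\|P\|\le\frac12$, and $P$ is a bounded homotopy equivalence. So $\iota-\pi$ is a bounded homotopy equivalence and its cone is contractible.
\end{proof}

\subsection{An acyclic hyperbolic complex}

\begin{thm}\label{thm:complex}
There is an acyclic, uniformly contractible, Gromov hyperbolic simplicial complex $X$ of dimension three and of bounded degree.
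\end{thm}

\begin{proof}
Let $K_0$ be a point and $K_{k+1}=K_k'$, and let $X$ be the telescope, with the finitely many types of prisms triangulated compatibly. It is acyclic by \Cref{prop:telescope}.

The map $\pi$ sends a set of diameter $\delta$ in $K_{k+1}$ to a set of diameter at most $\delta/20+2$ in $K_k$. If $\delta\le3$, then the image under $\pi'$ lies in the open star of a vertex, so the image under $\pi$ lies in its closed star. A ball of radius $r$ in $X$ can thus be pushed down the cylinders into a closed star, or into $K_0$, through a number of levels that depends only on $r$. This proves uniform contractibility.

The edges joining a vertex $v$ to $\pi(v)$ form a rooted tree. Together with the edges of the $K_k$ they form an augmented tree which is quasi-isometric to $X$. The estimate above shows that a long path within one level can be shortened by descending a level. So horizontal geodesics have bounded length, and an augmented tree with this property is hyperbolic \cite{Kai}.
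\end{proof}

\subsection{A weight on hyperbolic space}

\begin{prop}\label{prop:weight}
For some $k$ there is a smooth function $0<w\le1$ on $\Hy^k$ such that $\Omega(\Hy^k;w)$ is acyclic.
\end{prop}

\begin{proof}
By the embedding theorem of Bonk and Schramm \cite{BS}, the hyperbolic complex $X$ of bounded degree is quasi-isometric to a closed convex subset $U$ of some $\Hy^k$. Put $s=\dist(\cdot,U)$ and choose a smooth $w$ with $\frac12e^{-as}\le w\le e^{-as}$, where $a>2(k-1)$. Triangulate $\Hy^k$ with bounded geometry. By the de Rham theorem it suffices to consider weighted cochains.

Let $\rho_j$ be the nearest point projection onto the $j$-neighbourhood of $U$, for $j=0,1,\dots$. These maps are $1$-Lipschitz and consecutive ones are $1$-close. By induction over the skeleta we approximate them by chain maps $\phi_j$, joined by chain homotopies $h_j$, with the following properties. The chains $\phi_j\sigma$ and $h_j\sigma$ have uniformly bounded coefficients and lie uniformly close to $\rho_j(\sigma)$. If $j>s(\sigma)+C$, then $\phi_j\sigma=\sigma$ and $h_j\sigma=0$. Since $X$ is uniformly contractible and quasi-isometric to $U$, we can also arrange that $\phi_0$ factors through the chains of $X$, via chain maps of the same kind which approximate the quasi-isometry.

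The sum $h=\sum_jh_j$ is a homotopy between $\phi_0$ and the identity. Its entries are bounded. If a simplex $\tau$ occurs in $h\sigma$ or $\phi_0\sigma$, then it lies close to the geodesic from $\sigma$ to $U$, whence
\[
\big(w(\sigma)/w(\tau)\big)^{1/2}\le Ce^{-a\dist(\sigma,\tau)/2}.
\]
Balls in $\Hy^k$ have volume at most $Ce^{(k-1)r}$. By the Schur test, the transposes of $h$ and of the two factors of $\phi_0$ are bounded, where cochains on $\Hy^k$ are weighted by $w$ and cochains on $X$ are unweighted. Up to a bounded homotopy, the identity of the weighted complex thus factors through an exact complex.
\end{proof}

\section{A coarse structure on \texorpdfstring{$\R^3$}{R3}}\label{sec:coarse}

\subsection{A horoball made of expanders}

Let $\cH$ be the graph with vertices $(z,j)$, where $j\ge0$ and $z\in4^j\Z^3$. We join lattice neighbours with the same $j$, and we join $(z,j)$ to $(z,j+1)$ whenever both are vertices. We call $j$ the \emph{level} and $z$ the \emph{position} of a vertex. The level of an edge is the smaller level of its ends.

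Choose connected graphs $E_0,E_1,\dots$ of degree at most four such that $E_0$ is a point, their Laplacians have a uniform spectral gap above zero, their girths and sizes tend to infinity, $|E_j|\le|E_{j+1}|\le C|E_j|$ and $|E_j|=o(2^j)$. For instance, one can take the Cayley graphs of the groups $\mathrm{SL}_2(\Z/p)$ from \cite{Mar}, which are expanders by Selberg's theorem \cite{Lub}, and repeat each of them sufficiently often. For a vertex $a$ of $\cH$ of level $j$, let $E_a$ be a copy of $E_j$. Its vertices inherit the level and position of $a$.

\begin{lem}\label{lem:graph}
For every edge $ab$ of $\cH$, of level $j$, one can insert a matching of $\lceil|E_j|/2\rceil$ edges between $E_a$ and $E_b$ so that the resulting graph $\cG$ has the following property: the girth of the subgraph spanned by the vertices of level at least $J$ tends to infinity with $J$.
\end{lem}

\begin{proof}
All degrees will be at most $12$. Let $g_j$ be the largest integer with $12^{g_j}\le|E_j|/2$, or zero if this integer is negative. Insert the edges one at a time. When an edge of level $j$ is due, more than $|E_j|/2$ vertices on each side are still unused by the matching in question. So its ends can be chosen at distance at least $g_j$ in the graph built so far. A cycle in levels at least $J$ either lies in one $E_a$, or has a last inserted edge and hence length greater than $g_J$.
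\end{proof}

Level zero of $\cG$ is the standard lattice graph on $\Z^3$.

\subsection{Making the edges short}

In this subsection $\R^3$ carries the maximum norm. To each vertex $v$ of $\cG$ of level $j\ge j_0$ we assign numbers $x_v,y_v$, and to each edge $e$ of level $j\ge j_0$ a number $h_e$. They are odd multiples of $2^j$. The numbers $x_v,y_v$ lie within $4^j$ of the first two coordinates of the position of $v$, and $h_e$ lies within $4^j$ of the third coordinate of the position of an end of $e$. We require that two vertices, or two edges, of the same level $j$ receive different numbers in each coordinate if their positions are within $100\cdot4^j$ of each other. Each time there are at least $2^j$ candidates and only $o(2^j)$ forbidden values, so this is possible if $j_0\ge1$ is large.

If $v$ has level $j$ and position $z$, let
\[
\Pi_v=\{(x_v,y_v)\}\times[z_3-10\cdot4^j,\,z_3+10\cdot4^j].
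\]
For $e=vv'$ let $\Pi_e$ be the horizontal polygon at height $h_e$ from $(x_v,y_v)$ via $(x_{v'},y_v)$ to $(x_{v'},y_{v'})$. We call these sets \emph{pieces}. The choice of coordinates gives the following properties.
\begin{itemize}
\item The only intersections of different pieces are the points where $\Pi_e$ ends on $\Pi_v$ and $\Pi_{v'}$. In particular, the levels of intersecting pieces differ by at most one.
\item A piece of level $j$ has diameter at most $20\cdot4^j$ and stays at distance at least $2^j$ from the origin. Hence the family of pieces is locally finite.
\item The pieces of level at least $J$ are subcomplexes of the one-skeleton of the cubical grid of mesh $2^J$. Hence two of them either intersect or have distance at least $2^J$.
\end{itemize}

\begin{defn}
A \emph{step} joins two points of $\R^3$ which have distance at most one or lie in a common piece. Let $\varrho(x,x')$ be the least number of steps needed to get from $x$ to $x'$.
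\end{defn}

\begin{prop}\label{prop:contractible}
Every $\varrho$-ball is relatively compact. For every $r$ there is an $R$ such that each $\varrho$-ball of radius $r$ lies in a contractible subset of $\R^3$ of $\varrho$-diameter at most $R$.
\end{prop}

\begin{proof}
A \emph{cluster of radius $r$} is a union of pieces, each of which is reached from a fixed one by a chain of at most $r$ further pieces of the cluster in which consecutive members intersect. The levels in such a cluster differ by at most $2r$. So for any $J$ we have the following alternative: either all its pieces have level at least $J$, or its diameter in norm is bounded in terms of $r$ and $J$.

We claim that there are numbers $S_r$ such that each $\varrho$-ball $B$ of integer radius $r$ lies in the $S_r$-neighbourhood, in norm, of a set $\Gamma$ which is a point or a cluster of radius $r$. This is clear for $r=0$. The concentric ball of radius $r+1$ consists of the $1$-neighbourhood of $B$ and the pieces meeting $B$. Choose $J$ with $2^J>S_r$.

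Suppose that $\Gamma$ is a cluster all of whose pieces have level at least $J$. A piece of level at least $J$ which meets $B$ must then intersect $\Gamma$, and we add it to $\Gamma$. The other pieces meeting $B$ have diameter at most $20\cdot4^J$. Otherwise the diameter of $B$ in norm is less than $2^{J'}$, for some $J'$ depending only on $r$. The pieces of level at least $J'$ meeting $B$ then intersect pairwise. We take their union as the new $\Gamma$, or a point of $B$ if there are none, and the other pieces meeting $B$ have diameter at most $20\cdot4^{J'}$. This proves the claim, and with it relative compactness.

Finally choose $J$ such that $2^J>4S_r$ and such that the girth in \Cref{lem:graph} exceeds $10r+10$. By the alternative, either $B$ lies in a cube whose size is bounded in terms of $r$, or $\Gamma$ is a tree in the grid of mesh $2^J$. In the second case the $S_r$-neighbourhood of $\Gamma$ is a regular neighbourhood. It is contractible and has $\varrho$-diameter at most $2S_r+2r+3$.
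\end{proof}

\subsection{An acyclic complex over \texorpdfstring{$(\R^3,\varrho)$}{R3}}

\begin{prop}\label{prop:Y}
There is an acyclic cell complex $Y$ of bounded geometry which contains $\cG$ and has the following property. Its vertices are partitioned by finite subtrees $Y_z\ni z$, for $z\in\Z^3$, and $\varrho(z,z')\le C$ whenever an edge joins $Y_z$ to $Y_{z'}$.
\end{prop}

\begin{proof}
Define a proper map $f_0\colon\cG\to\R^3$ as follows. Vertices of level less than $j_0$ go to their positions, and every other vertex $v$ goes to a point of $\Pi_v$. An edge $e=vv'$ of level at least $j_0$ is mapped along $\Pi_v\cup\Pi_e\cup\Pi_{v'}$, and the remaining edges are mapped linearly. The images of the edges have uniformly bounded $\varrho$-diameter. Let $\lambda\ge7$ bound the Euclidean lengths of the linearly mapped edges.

Pick a point $o$ outside the image of $f_0$. Choose radii $0<r_0=r_1\le r_2\le\dots$ tending to infinity, with $r_{k+1}\le\min(2r_k,r_k+1)$, such that the closed Euclidean ball $\bar B(o,r_0)$ misses the image. We let them increase so slowly that $f_0$ is $10^k\lambda$-Lipschitz on every edge whose image meets $\bar B(o,r_{k+1})$.

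We construct complexes $K_k$ and proper maps $f_k\colon K_k\to\R^3\setminus B(o,r_k)$, starting from $\cG$ and $f_0$. On $K_k'$ let $f_{k+1}$ be $f_k\circ\pi'$ followed by the radial retraction onto the complement of $B(o,r_{k+1})$. For $z\in\Z^3$ put $z_0=z$, and let $z_{k+1}$ be a vertex of $K_k'$ with $\pi'(z_{k+1})=z_k$. Then $f_k(z_k)=z$ as long as $|z-o|\ge r_k$.

At every stage, including $k=0$, we add some edges before passing to the next one. Assign to each vertex $v$ a lattice point $z$ with $|z-f_k(v)|\le2$ and $|z-o|\ge r_k$. The corner farthest from $o$ of a unit cube containing $f_k(v)$ will do, but to $z_k$ we assign $z$ itself if $|z-o|\ge r_k$. Arrange the finitely many vertices assigned to $z$ in a path, inserting edges where necessary. Map each new edge to a path of length at most $7$ outside $B(o,r_k)$. The result is $K_k$. Its degree is at most $27$.

Let $Y$ be the telescope of the $K_k$. It is acyclic by \Cref{prop:telescope}. Let $Y_z$ be the union of the paths belonging to $z$ and of the cylinder edges $z_kz_{k+1}$ between them. This is a finite tree, since $r_k\to\infty$.

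Passing from $f_k$ to $f_{k+1}$ divides Lipschitz constants on simplices by at least $10$. By the choice of the radii, each simplex of $K_k$ is therefore either mapped $\lambda$-Lipschitz, or it descends from an edge of $\cG$, has not been moved, and is mapped into the image of that edge. So all simplices have images of uniformly bounded $\varrho$-diameter. For a vertex $v$ of $K_k'$, the points $\pi(v)$ and $\pi'(v)$ lie in one simplex, and the retraction moves points by at most one. This bounds the cylinder edges as well.
\end{proof}

\section{An acyclic three-manifold}\label{sec:three}

For a locally finite framed link $L$ in a three-manifold $F$ we denote by $F_L$ the result of surgery on $L$. It is the union of the exterior of $L$ and the surgery tori. The goal of this section is the following theorem.

\begin{thm}\label{thm:three}
There are an acyclic complete oriented three-manifold $F$ of bounded geometry, a surjection $f\colon F\to\Z^3$, a locally finite framed link $L\subset F$ and a diffeomorphism $h\colon F_L\to\R^3$ such that:
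\begin{enumerate}
\item the images under $f$ of unit balls and of components of $L$ have uniformly bounded $\varrho$-diameter;
\item $\varrho(h(x),f(x))$ is bounded on the exterior of $L$, and the images under $h$ of the surgery tori have uniformly bounded $\varrho$-diameter;
\item for each $z\in\Z^3$, the set $\{x\in F\mid\varrho(f(x),z)\le3\}$ lies in the $1$-neighbourhood of one component of $L$.
\end{enumerate}
\end{thm}

We start with the disjoint union of Euclidean $\R^3$ and one sphere $S^3$ for each vertex of $Y$ outside $\Z^3$. For each edge of $Y$ which is not an edge of the lattice graph, we perform an oriented connected sum between the corresponding spheres or lattice points. We use one fixed metric on the spheres and isometric necks, attached in small flat balls which are uniformly separated. The result $F_0$ is a three-manifold over the one-skeleton of $Y$, with finitely many local isometry types at each scale.

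\subsection{Vanishing of the index}

\begin{prop}\label{prop:index}
We have $\ind(F_0)=0$ in $\KO_{-1}(\Cu(Y))$.
\end{prop}

\begin{proof}
\emph{Step 1: $\ind(F_0)=\ind(\R^3)$.} This is a relative index argument as in \cite{GL,Bun}. Let $N=\R^3\sqcup\coprod S^3$. Let $T$ and $T'$ be the operators of $F_0$ and $N$ for a normalizing function that gives them very small propagation. Choose a smooth function $\theta$ with values in $[0,\pi/2]$ on the common part of $F_0$ and $N$ which vanishes near the necks, equals $\pi/2$ outside slightly larger neighbourhoods, and has the same shape at every neck. Extend it by zero. With $c_t=\cos t\theta$ and $s_t=\sin t\theta$, the operators
\[
T_t=\begin{pmatrix}\frac12(c_tT+Tc_t)&s_t\\ s_t&-\frac12(c_tT'+T'c_t)\end{pmatrix},\qquad t\in[0,1],
\]
form an operator homotopy of cycles which starts at $T\oplus-T'$. The operator $T_1$ is the direct sum of an involution and of copies of a single self-adjoint Fredholm operator, one for each neck. Adding the kernel projections of these copies is a compact perturbation in the module sense, and it makes $T_1$ invertible. So $\ind(F_0)=\ind(N)$. For the same reason the spheres contribute nothing to $\ind(N)$.

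\emph{Step 2: $\ind(\R^3)=0$ over $\cH$.} Let $N_j$ be $\R^3$ with all lengths divided by $4^j$, placed over level $j$ of $\cH$. The identity maps $N_j\to N_{j+1}$ move points a bounded distance in $\cH$ and multiply $D$ by $4$. Hence $\coprod_{j\ge0}N_j$ and $\coprod_{j\ge1}N_j$ have the same index in $\KO_{-1}(\Cu(\cH))$, and additivity gives $\ind(N_0)=0$.

\emph{Step 3: from $\cH$ to $Y$.} Define an isometry $W\colon\ell^2(\cH)\to\ell^2(Y)$ by $W\delta_a=|E_a|^{-1/2}1_{E_a}$. We claim that $W\Cu(\cH)W^*\subset\Cu(Y)$. The projection $p=WW^*$ is the kernel projection of the Laplacian of $\coprod E_a$, and it lies in $\Cu(Y)$ because of the uniform spectral gap. The algebra $\Cu(\cH)$ is generated by bounded functions and by partial translations $t$ along edges. For functions the claim is now clear. Given $t$, let $\tilde t$ be the partial translation along the corresponding matchings in $\cG$. If $t\delta_a=\delta_b$, then
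\[
p\tilde t\,W\delta_a=\frac{\#\{\text{edges between }E_a\text{ and }E_b\}}{\sqrt{|E_a||E_b|}}\,W\delta_b,
\]
and this factor is bounded away from zero. So $WtW^*$ is the product of $p\tilde tp$ and a bounded function, which proves the claim.

Conjugation by $W$ is thus a homomorphism $\Cu(\cH)\to\Cu(Y)$. It restricts to the identity of $\Cu(\Z^3)$, because $E_0$ is a point. By naturality it maps the index of $\R^3$ over $\cH$ to the index of $\R^3$ over $Y$.
\end{proof}

\subsection{Creating the gap by Dehn surgery}

Map the one-skeleton of $Y$ into $F_0$ in the obvious way, and let $c_i\subset F_0$ be the boundary loops of the two-cells of $Y$. Choose closed two-forms $\tau_i$ which are Poincar\'e dual to the $c_i$, supported near them, and of finitely many local types. We index them by a subset of the union of finitely many copies of the vertex set of $Y$. Then $J\delta_i=(0,*\tau_i)$ defines a module map $J\colon\cA^l\to\cE(F_0)$, where $\cA=\Cu(Y)$.

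\begin{lem}\label{lem:matrices}
There are bounded matrices $\Xi$ and $A=A^*$ of finite propagation over $Y$ such that
\begin{equation}\label{eq:bordered}
\begin{pmatrix}D&J\Xi\\ \Xi^*J^*&A\end{pmatrix}
\end{equation}
is invertible.
\end{lem}

\begin{proof}
The cubes, spheres and necks of $F_0$ are simply connected, so $\ell^2$-cycles of dimension at most one can be pushed into the one-skeleton of $Y$. As $Y$ is acyclic, every $\ell^2$-chain of dimension zero is a boundary, and every $\ell^2$-cycle of dimension one is homologous to $\sum x_ic_i$ for some $x\in\ell^2$. By Poincar\'e duality and the de Rham theorem, every $L^2$-form of degree three on $F_0$ has an $L^2$-primitive, and every closed $L^2$-form of degree two equals $da+\sum x_i\tau_i$ with $a\in L^2$ and $x\in\ell^2$. Together with the Hodge decomposition this says that $(u,x)\mapsto Du+Jx$ is onto. Hence $D^2+JJ^*$ is invertible.

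Take $K$ and $A$ from \Cref{prop:index} and \Cref{lem:border}. Then $K=DS+J\Xi$, where $S=D(D^2+JJ^*)^{-1}K$ and $\Xi=J^*(D^2+JJ^*)^{-1}K$. The congruence by $\left(\begin{smallmatrix}1&-S\\0&1\end{smallmatrix}\right)$ replaces $K$ with $J\Xi$ and $A$ with another self-adjoint matrix over $\cA$. Finally approximate both matrices by matrices of finite propagation.
\end{proof}

\begin{prop}\label{prop:dehn}
There is a framed link in $F_0$, with components of uniformly bounded diameter and finitely many local types, such that surgery on it gives an acyclic manifold $F$ of bounded geometry.
\end{prop}

\begin{proof}
Let $I$ be the index set of $A$. Consider a family $\sigma=(\sigma_j)_{j\in I}$ of closed two-forms, uniformly bounded and supported uniformly close to their indices, and a bounded matrix $B$. We call $(\sigma,B)$ \emph{solvable} if for every closed $L^2$-form $\omega$ of degree two and every $y\in\ell^2(I)$ there are an $L^2$-form $a$ and $x\in\ell^2(I)$ with
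\begin{equation}\label{eq:system}
da+\sum_jx_j\sigma_j=\omega,\qquad \int a\wedge\sigma_j+(Bx)_j=y_j.
\end{equation}
This holds if $D$, bordered by $*\sigma$ and $B$ as in \eqref{eq:bordered}, is invertible. Indeed, solve with right hand side $(0,*\omega,y)$. The differential of the function component of the solution is then both exact and coclosed, so it vanishes.

Suppose that $\sigma_j'=\sigma_j+d\beta_j$, where the $\beta_j$ are bounded and supported in the same way. Substituting $a-\sum x_j\beta_j$ for $a$ shows that if $(\sigma,B)$ is solvable, then so is $(\sigma',B+\Lambda)$, where
\[
\Lambda_{ij}=\int\beta_i\wedge\sigma_j+\beta_j\wedge\sigma_i+\beta_i\wedge d\beta_j.
\]

\emph{Choice of the link.} Let $\kappa$ be a large integer. Round the entries of $\kappa\Xi$ to integers $\Xi^\kappa_{ij}$, keeping the zero entries, and put $\sigma_j=\sum_i\Xi^\kappa_{ij}\tau_i$. The loops and forms in this sum lie in a ball $U_j$ around $j$ whose radius does not depend on $\kappa$. Choose disjoint oriented knots $k_j\subset U_j$ representing $\sum_i\Xi^\kappa_{ij}[c_i]\in H_1(U_j;\Z)$, and Thom forms $\sigma_j'$ supported in the interiors of disjoint tubes $V_j$ around them. Then $\sigma_j'=\sigma_j+d\beta_j$ with $\beta_j$ compactly supported in $U_j$. The entries $\Lambda_{ij}$ and $A_{ij}$ vanish unless $i$ and $j$ are within a distance $R$ independent of $\kappa$.

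Replace $k_i$ by its band sum with a meridian of $k_j$, where $j\ne i$. This changes $\beta_i$ by the dual form $\gamma$ of the band and the meridian disc, and so it changes $\Lambda_{il}$, for $l\ne i$, by $\int\gamma\wedge\sigma_l'=\pm\delta_{lj}$. Both signs are available. Repeating this for all pairs within distance $R$, we achieve
\[
|\Lambda_{ij}+\kappa^2A_{ij}|\le1\qquad(i\ne j),
\]
while the entries for all other pairs remain zero.

For a longitude $\lambda_j\subset\partial V_j$ choose a one-form $\vartheta_j$ on $V_j$ with $d\vartheta_j=\sigma_j'$ and period zero along $\lambda_j$. Put $\Phi_j=\int\vartheta_j\wedge\sigma_j'$. Changing the framing changes $\Phi_j$ by an arbitrary integer, so we can achieve $|\Phi_j-\Lambda_{jj}-\kappa^2A_{jj}|\le1$.

For fixed $\kappa$ all these choices can be made with finitely many local types. To see this, colour $I$ by finitely many colours so that indices of equal colour are far apart. Treat one colour at a time, and let each choice depend only on the local configuration and on the bounded integers involved.

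Let $\Phi$ be the diagonal matrix of the $\Phi_j$ and $B=\Phi-\Lambda$. Then $\|B-\kappa^2A\|\le C$ and $\|\Xi^\kappa-\kappa\Xi\|\le C$, with $C$ independent of $\kappa$. After division of the border by $\kappa$ and of the corner by $\kappa^2$, the operator bordered by $*\sigma$ and $B$ is within $O(1/\kappa)$ of \eqref{eq:bordered}. For large $\kappa$ it is therefore invertible. So $(\sigma,B)$ is solvable, and hence so is $(\sigma',\Phi)$.

\emph{Acyclicity.} Let $F$ be the surgered manifold, with a metric of finitely many local types. It is quasi-isometric to $Y$, so its $\ell^2$-chains of dimension zero are boundaries. By duality $\Omega(F;1)$ is exact in degree three.

Let $\omega$ be a closed $L^2$-form of degree two on $F$. Solid tori have no second cohomology. Subtracting an exact form, we may thus assume that $\omega$ vanishes near the surgery tori. We view it as a form on $F_0$ which vanishes near the $V_j$, and solve \eqref{eq:system} for $(\sigma',\Phi)$ with $y=0$. Then $da=\omega$ outside the $V_j$, and $a+x_j\vartheta_j$ is closed on $V_j$. Hence the period of $a$ along $\lambda_j$ is
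\[
\int(a+x_j\vartheta_j)\wedge\sigma_j'=\int a\wedge\sigma_j'+\Phi_jx_j=0.
\]
So $a$ extends from a collar of $\partial V_j$ to a closed form on the surgery torus, with a uniform norm bound. This gives an $L^2$-primitive of $\omega$ on $F$, and \Cref{lem:basic}(i) applies.
\end{proof}

\subsection{Returning to \texorpdfstring{$\R^3$}{R3}}

\begin{proof}[Proof of \Cref{thm:three}]
Let $F$ be as in \Cref{prop:dehn}. Compose a quasi-isometry from $F$ to the vertices of $Y$, compatible with the construction, with the map that sends $Y_z$ to $z$. This defines $f$. By \Cref{prop:Y}, unit balls have images of bounded $\varrho$-diameter and $\varrho$-bounded sets have relatively compact preimages. The link $L$ has three kinds of components.

The first are the cores of the surgery tori, framed so that surgery on them gives back $F_0$.

The spheres belonging to a tree $Y_z$ can be absorbed into a small ball around $z$. This identifies $F_0$ with $\R^3$ with one handle $S^2\times[0,1]$ for each edge of $Y$ which lies neither in the lattice graph nor in a tree $Y_z$. The two feet of such a handle have bounded $\varrho$-distance, so we can join them by an arc of bounded $\varrho$-diameter. These arcs form a locally finite family, and we take them disjoint. Closing them up through the handles gives the components of the second kind, which we push off the tubes $V_j$. Each of them meets the middle sphere of its handle once. Surgery on it, with any framing, removes the handle by a diffeomorphism supported near the handle and the arc.

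For $z\in\Z^3$, the set in (iii) lies in a relatively compact connected open subset of $F$ whose image has uniformly bounded $\varrho$-diameter. Here we use that the trees $Y_z$ are finite and that steps can be realized by paths. Choose a $\frac12$-dense embedded arc in this subset, so that all these arcs are disjoint from each other and from the previous components. The boundary of a thin band along the arc is an unknot, and we give it framing one. These are the components of the third kind. Surgery on such an unknot does not change the manifold, up to a diffeomorphism supported near the arc.

In each of the three stages, the diffeomorphism is supported in disjoint sets of uniformly bounded $\varrho$-diameter. Their composition $h$ therefore satisfies (ii), and (i) and (iii) hold by construction.
\end{proof}

\section{The counterexample}\label{sec:final}

Let $F,L,f,h$ be as in \Cref{thm:three}, and let $w$ be the weight on $\Hy=\Hy^k$ from \Cref{prop:weight}.

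\subsection{The metric}

Choose disjoint tubes around the components of $L$. If they are thin enough, we may assume after a $2$-bi-Lipschitz change of the metric that each of them is flat:
\[
du^2+dt^2+(\delta-t)^2d\theta^2,\qquad u\in\R/\ell\Z,\quad 0\le t\le\delta.
\]
Here $t$ is the distance from the boundary of the tube, and the circles on which only $u$ varies are the framing longitudes. The numbers $\ell$ and $\delta\le\frac14$ depend on the component. All constants below are independent of them.

For $z\in\Hy$ we define a metric $g_z$ on $F_L$. Outside the tubes it is the metric of $F$. Choose a non-decreasing smooth function $\gamma$ which is zero for $t\le\delta/2$ and one for $t\ge3\delta/4$, and put
\[
b(t,z)=(1-\gamma(t))(\delta-t)+\gamma(t)\,\delta^2w(z),\qquad 0\le t\le\delta+2.
\]
This function is non-increasing in $t$ and satisfies
\begin{equation}\label{eq:b}
0<b\le\delta,\qquad\int_0^{\delta+2}b\,dt\le3\delta^2.
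\end{equation}
Let $Q$ be a Riemannian disc of diameter at most $10$ whose boundary collar is the flat cylinder $\R/\ell\Z\times[\delta,\delta+2]$. We replace the tube by the region $0\le t\le\delta$ with the metric $du^2+dt^2+b^2d\theta^2$, followed by the \emph{cap} $Q\times S^1$ with the metric $g_Q+(\delta^2w(z))^2d\theta^2$. We regard the part of $Q$ beyond the collar as lying at $t>\delta+2$.

\begin{defn}
Let $M$ be $F_L\times\Hy$ with the smooth Riemannian metric $g_z+g_\Hy$.
\end{defn}

\subsection{The spectral gap}

\begin{lem}\label{lem:fibre}
For every Riemannian manifold $Q'$ and every $0<\varepsilon\le1$, the manifold $Q'\times\Hy\times S^1$ with the metric $g_{Q'}+g_\Hy+\varepsilon^2w^2d\theta^2$ is acyclic. Primitives can be chosen with a norm bound independent of $Q'$ and $\varepsilon$.
\end{lem}

\begin{proof}
The rotation invariant forms make up $\Omega(Q'\times\Hy;\varepsilon w)$ and $\Omega(Q'\times\Hy;(\varepsilon w)^{-1})\wedge d\theta$. Both complexes are acyclic, with uniform bounds, by \Cref{prop:weight} and \Cref{lem:basic}. On the forms whose rotational average vanishes, $\partial_\theta^{-1}\iota_{\partial_\theta}$ is a contraction by Cartan's formula, and its norm is at most $\sup\varepsilon w\le1$.
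\end{proof}

\begin{prop}\label{prop:gap}
The manifold $M$ is acyclic.
\end{prop}

\begin{proof}
Let $\omega$ be a closed $L^2$-form on $M$. We work in all tubes simultaneously.

\emph{Step 1.} By \Cref{lem:fibre}, $\omega$ has a primitive $\eta$ on the region $t>\delta$. Subtracting $d(\psi\eta)$ for a cut-off function $\psi$ of $t$ with bounded derivative, we may assume that $\omega=0$ for $t\ge\delta+\frac12$.

\emph{Step 2.} We show that $\omega$ has an $L^2$-primitive on the open set $O\subset M$ obtained by deleting the regions $t\ge\delta+2$. In a tube write $\omega=\omega^\perp+\omega^0+\omega^1\wedge d\theta$, where $\omega^\perp$ has rotational average zero and $\omega^0,\omega^1$ involve neither $\theta$ nor $d\theta$. Define
\[
K\omega=\partial_\theta^{-1}\iota_{\partial_\theta}\omega^\perp
+\frac4\delta\int_0^{\delta/4}\!\int_{t_0}^t\iota_{\partial_t}\omega^0\,dt'\,dt_0
-\Big(\int_t^{\delta+2}\iota_{\partial_t}\omega^1\,dt'\Big)\wedge d\theta.
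\]
Let $\pr$ be the projection to $\R/\ell\Z\times\Hy$, and let $\bar\omega$ be the average of the restrictions of $\omega^0$ to the slices $t=t_0\in[0,\delta/4]$. As $\omega$ is closed and vanishes near $t=\delta+2$, we have $dK\omega=\omega-\pr^*\bar\omega$.

The norms of $\omega^0$ and $\omega^1$ carry the weights $b$ and $b^{-1}$. Since $b$ is non-increasing in $t$, the Cauchy--Schwarz inequality gives $\|K\omega\|\le C\|\omega\|$. On the region $t\le\delta/4$ we even have $\|K\omega\|\le C\delta\|\omega\|$. This is clear for the first two terms, and for the third it follows from
\[
\Big|\int_t^{\delta+2}\iota_{\partial_t}\omega^1\,dt'\Big|^2\le\int b\,dt'\cdot\int|\omega^1|^2b^{-1}dt',
\]
from \eqref{eq:b} and from $\int_0^{\delta/4}b^{-1}dt\le1$. Also $\delta\|\bar\omega\|\le C\|\omega\|$, so that $\|\pr^*\bar\omega\|\le C\|\omega\|$ by \eqref{eq:b}.

Let $\chi(t)$ vanish near $t=0$, equal one for $t\ge\delta/4$, and satisfy $|\chi'|\le8/\delta$. The estimates show that $\omega_1=\omega-d(\chi K\omega)$ is a closed $L^2$-form on $O$. It equals $\pr^*\bar\omega$ for $t\ge\delta/4$. We can therefore transplant it to a closed $L^2$-form on $F\times\Hy$ by using $\pr^*\bar\omega$ on the inner parts of the original flat tubes. The manifold $F\times\Hy$ is acyclic by \Cref{lem:basic}(iii), so there $\omega_1=d\eta$ with $\eta\in L^2$.

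On the flat tube $t\ge\delta/4$ define $K'$ by the same formula as $K$, with $t_0\in[\delta/4,\delta/2]$ and with the centre $t=\delta$ as the upper limit. It has norm at most $C\delta$. No boundary term arises at the centre, as one checks on smooth forms, and $K'd\eta=K'\pr^*\bar\omega=0$. Hence $dK'\eta=\eta-\pr^*\bar\eta$, where $\delta\|\bar\eta\|\le C\|\eta\|$. Cutting off $K'\eta$ between $\delta/4$ and $\delta/2$ and subtracting its differential, we obtain an $L^2$-primitive of $\omega_1$ which equals $\pr^*\bar\eta$ for $t\ge\delta/2$. By \eqref{eq:b} it transplants back to an $L^2$-primitive of $\omega_1$ on $O$. Adding $\chi K\omega$ gives one of $\omega$.

\emph{Step 3.} The primitive $\eta$ of $\omega$ found in Step 2 is closed on the region $\delta+\frac12<t<\delta+2$. By \Cref{lem:fibre} it equals $d\xi$ there, with $\|\xi\|\le C\|\eta\|$. Let $\psi(t)$ be zero for $t\le\delta+1$ and one for $t\ge\delta+\frac32$. Then $\eta-d(\psi\xi)$ extends by zero to an $L^2$-primitive of $\omega$ on $M$.
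\end{proof}

\subsection{Uniform contractibility and consequences}

\begin{thm}\label{thm:main}
For every $n\ge k+3$ there is a complete, uniformly contractible Riemannian metric on $\R^n$ whose Hodge Laplacian satisfies $\Delta\ge1$ in all degrees.
\end{thm}

\begin{proof}
We claim that the diffeomorphism $h\times\mathrm{id}\colon M\to(\R^3,\varrho)\times\Hy$ is a coarse equivalence.

A path of length less than one in $M$ either stays in the region $t>\delta$ of a single cap, or it stays in $O$. In the first case its image is uniformly bounded by \Cref{thm:three}(ii). Collapsing the regions $t\ge\delta/2$ onto the link and stretching the regions $t\le\delta/2$ gives a Lipschitz map $O\to F\times\Hy$. So in the second case the image is uniformly bounded by \Cref{thm:three}(i) and (ii).

Conversely, moving in the direction of $\Hy$ has the same length in $M$ as in $\Hy$, so we may fix $z$. Every point of $F_L$ has bounded $g_z$-distance from the exterior of the tubes. Paths in $F$ between points of the exterior can be led around the tubes at the cost of a bounded factor in length. Any two points on the boundary of one tube have bounded $g_z$-distance, because one can pass through its cap. Now let $x,x'$ lie in the exterior, with $\varrho(f(x),f(x'))\le R$. Join $f(x)$ to $f(x')$ by a chain of at most $R+1$ lattice points in which consecutive ones have $\varrho$-distance at most $3$. \Cref{thm:three}(iii) gives a corresponding chain of components of $L$ in which consecutive ones have distance at most $2$ in $F$. So the $g_z$-distance of $x$ and $x'$ is at most $C(R+1)$, and the claim follows.

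By \Cref{prop:contractible}, balls in $M$ are therefore relatively compact, and $M$ is uniformly contractible. In particular $M\cong\R^{k+3}$ is complete. By \Cref{prop:gap} and \Cref{lem:basic}, the product $M\times\R^{n-k-3}$ has an invertible Hodge Laplacian, and it is again complete and uniformly contractible. Rescaling the metric gives $\Delta\ge1$.
\end{proof}

\begin{cor}\label{cor:thom}
Let $n$ be even and give $\R^n$ a metric as in \Cref{thm:main}. Then the Thom class of a point is not in the image of the coarse co-assembly map away from that point, in the sense of \cite{EW}.
\end{cor}

\begin{proof}
A preimage would be represented by a bounded smooth function $u$ with values in $1+\mathfrak K$, where $\mathfrak K$ denotes the compact operators, which is unitary outside a compact set and whose gradient tends to zero at infinity. Let $\rho$ be a slowly varying function which vanishes on a large compact set and equals one outside a larger one. Apply the usual formula for the boundary map to the lift $1+\rho(u-1)$. This represents the Thom class by a projection valued function $p$ with arbitrarily small gradient which equals a constant $p_0$ outside a compact set. After an approximation we may assume that $p$ and $p_0$ are matrix valued.

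The signature operator is invertible, and its commutator with $p$ is small. So it remains invertible after twisting with $p$ or with $p_0$, and the difference of the two indices is zero. By the relative index theorem \cite{GL,Bun} this difference is $\pm2^{n/2}$, a contradiction.
\end{proof}

\end{document}
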